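\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\modulus}[1]{\left\lvert #1 \right\rvert}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Bounded positive semigroups on $L^p$]{Bounded positive semigroups on $L^p$: pointwise asymptotics and maximal regularity}
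\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$. Positive contraction semigroups on $L^p$ satisfy the pointwise ergodic theorem, admit a bounded $H^\infty$-calculus, and have maximal regularity if they are analytic. We show that all three theorems fail for positive semigroups that are bounded by $1+\varepsilon$. In particular, there is a positive power-bounded operator on $L^p(0,1)$ for which the ergodic averages of the constant function are unbounded almost everywhere. The averages can grow faster than $(\log n)^\beta$ along subsequences for any $\beta<1/p$, and the exponent $1/p$ is optimal. Moreover, every interval in $(1,\infty)$ that contains $2$ is the exact set of exponents for which some consistent family of positive analytic semigroups has maximal regularity.
\end{abstract}

\maketitle

\section{Introduction}

The spectral and asymptotic theory of positive semigroups makes little use of contractivity. Arora \cite{Arora} derives cyclicity of the peripheral spectrum from boundedness, and strong convergence from compactness of orbits together with analyticity and irreducibility. Both results even hold for uniformly eventually positive semigroups in the sense of \cite{DGK}. For single positive operators, cyclicity needs no growth condition at all \cite{Dobrick}. The same is true for the equality of spectral bound and growth bound on $L^p$; see \cite{Weis95} for the positive and \cite{Arnold} for the eventually positive case.

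Three central theorems on $L^p$, $1<p<\infty$, do assume contractivity. Whether boundedness is enough for them has to be decided before one can hope for versions under eventual positivity.

The first is Akcoglu's ergodic theorem \cite{Akcoglu}. If $T$ is a positive contraction, then the averages $\frac1n\sum_{j=1}^nT^jf$ satisfy a maximal inequality in $L^p$ and converge almost everywhere. It is a classical problem whether this remains true for positive power-bounded operators; see \cite[Chapter~5]{Krengel} and \cite{Emilion} for background. There are counterexamples if positivity is dropped \cite{Feder} or if $p=1$ \cite{DerriennicLin}, while the answer is affirmative if $T$ has a positive inverse \cite{MartinReyes}. An affirmative answer for all positive operators with bounded averages is asserted by Brunel \cite{Brunel}, whose proof is the subject of \cite{Sato}. Our results show that this assertion does not hold.

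The second is the theorem of Weis \cite{WeisNew} that positive, contractive, analytic semigroups on $L^p$ have maximal regularity. Analyticity alone is not enough, by Kalton and Lancien \cite{KaltonLancien}. Fackler \cite{Fackler16} found positive counterexamples on the lattices $\ell^p(\ell^q)$ with $p\ne q$. He also found semigroups on the $L^p$-scale, without a positivity requirement, that have maximal regularity exactly for a prescribed interval of exponents. The case of positive semigroups on $L^p$ itself was left open; see also the survey \cite{Fackler15}.

The third is the boundedness of the $H^\infty$-calculus for negative generators of positive contraction semigroups \cite{Duong,HieberPruess}.

\subsection*{Contributions and organisation of the article}

We prove that none of these theorems extends to bounded positive semigroups, however close the bound is to $1$.

\begin{enumerate}[\upshape (a)]
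\item Section~\ref{sec:matrices} contains an explicit family of positive matrix semigroups. They are bounded and analytic uniformly in the dimension, but their maximal functions grow like a power of the dimension (Theorem~\ref{thm:matrices} and Corollary~\ref{cor:maximal}).

\item In Section~\ref{sec:pointwise}, we disprove the pointwise ergodic theorem for positive power-bounded operators and bounded positive semigroups (Theorem~\ref{thm:divergence}). The example is analytic and irreducible and converges strongly to $0$. We also determine the optimal logarithmic exponent of divergence. It equals $1/p$, both for positive and for eventually positive semigroups (Proposition~\ref{prop:upper}).

\item In Section~\ref{sec:regularity}, we construct positive analytic semigroups on $L^p$, $p\ne2$, without maximal regularity. The set of good exponents can be any interval containing $2$ (Theorem~\ref{thm:regularity}).

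\item Section~\ref{sec:calculus} treats the $H^\infty$-calculus, which fails for $p=2$ as well (Theorem~\ref{thm:calculus}).
\end{enumerate}

Several ingredients come from earlier work. Lacunary eigenvalues are a standard source of counterexamples for sectorial operators \cite{BaillonClement,KaltonLancien}. Triangular operator matrices with a contractive diagonal go back to Foguel \cite{Foguel} and also underlie the positive examples in \cite{Fackler16}. The gap between the norm of a triangular matrix and the norms of its rectangular corners, used in Section~\ref{sec:regularity}, is familiar from triangular truncation \cite{KwapienPelczynski}. The jump law in Section~\ref{sec:matrices} is Sibuya's \cite{Sibuya}, and Lemma~\ref{lem:overshoot} is a discrete form of the Dynkin--Lamperti overshoot law \cite[Section~XIV.3]{Feller} combined with Hilbert's inequality.

\subsection*{Notation and preliminaries}

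All spaces are complex and all measures are $\sigma$-finite. Unless stated otherwise, $1<p<\infty$, and $p'$ is the conjugate exponent. We write $\one$ for the constant function with value $1$ and $\Res(\lambda,A):=(\lambda-A)^{-1}$. A $C_0$-semigroup $(e^{tA})_{t\ge0}$ is \emph{individually eventually positive} if the orbit of each $f\ge0$ is positive from some time on. Its \emph{Ces\`aro means} are
\[
 C_tf:=\frac1t\int_0^te^{sA}f\dx s .
\]
Pointwise statements refer to a jointly measurable version of $(s,x)\mapsto(e^{sA}f)(x)$, so that $t\mapsto C_tf(x)$ is continuous on $(0,\infty)$ for almost every $x$.

We fix the sector $\Sigma:=\{\lambda\ne0:\modulus{\arg\lambda}\le3\pi/4\}$ and note that
\begin{equation}\label{eq:sector}
 \modulus{\lambda+d}\ge\tfrac12\max\{\modulus\lambda,d\}\qquad(\lambda\in\Sigma,\ d>0).
\end{equation}
Each of our generators $A$ is compared with $-D$, where $D$ is multiplication by a strictly positive function. For a closed, densely defined operator $A$ on $L^p$ whose resolvent set contains $\Sigma$, put
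\[
 \Delta_p(A,D):=\sup_{\lambda\in\Sigma}\norm{\lambda\Res(\lambda,A)-\lambda(\lambda+D)^{-1}}_{L^p\to L^p}.
\]
This number does not change if $A$ and $D$ are multiplied by the same positive scalar. For an $\ell^p$-direct sum, it is the supremum of the values for the summands. Moreover, $\Delta_{p'}(A',D)=\Delta_p(A,D)$.

\begin{lemma}\label{lem:analytic}
If $\Delta_p(A,D)<\infty$, then $A$ generates a bounded analytic semigroup and $\norm{e^{tA}}\le1+C_0\Delta_p(A,D)$ for all $t\ge0$, with an absolute constant $C_0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:sector}, $\lambda\Res(\lambda,A)$ is bounded on $\Sigma$, which gives the first claim \cite[Theorem~II.4.6]{EngelNagel}. Let $\Gamma_t$ be the boundary of $\{\lambda\in\Sigma:\modulus\lambda\ge1/t\}$. Then
\[
 e^{tA}-e^{-tD}=\frac1{2\pi i}\int_{\Gamma_t}e^{\lambda t}\big(\Res(\lambda,A)-(\lambda+D)^{-1}\big)\dx\lambda .
\]
The integral of $\modulus{e^{\lambda t}/\lambda}$ with respect to arc length on $\Gamma_t$ is finite and independent of $t$, and $\norm{e^{-tD}}\le1$.
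\end{proof}

\section{A family of matrix semigroups}\label{sec:matrices}

Let $0<\alpha<1$ and $n\in\bbN$. On $\bbC^n$, let $S$ be the nilpotent shift with $Se_i=e_{i+1}$ for $i<n$ and $Se_n=0$. Put $d_i:=2^{-i}$ for $i\in\bbZ$, let $D:=\operatorname{diag}(d_1,\dots,d_n)$, and define
\[
 M=M_{\alpha,n}:=-(I-S)^\alpha D
\]
by means of the binomial series.

\begin{theorem}\label{thm:matrices}
The matrix $M+D$ is positive, and the following assertions hold.
\begin{enumerate}[\upshape (a)]
\item If $\alpha\le\alpha_0<1/p$, then $\Delta_p(M,D)\le C\alpha$, where $C$ depends only on $p$ and $\alpha_0$.
\item For each $k\in\{1,\dots,n\}$, there is a number $v_k\ge k^\alpha$ such that
\[
 \big(\lambda\Res(\lambda,M)\one\big)_k\ge\frac{v_k}6\quad\text{for }\lambda=d_k,
 \qquad
 \big(\lambda\Res(\lambda,M)\one\big)_k\le\frac{v_k}{16}\quad\text{for }\lambda=\frac{d_k}{15}.
\]
\end{enumerate}
\end{theorem}

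The matrix $M$ describes particles that wait at site $i$ for a time of order $2^i$ and then make a heavy-tailed jump to the right. Start with one unit of mass at every site. By time $2^k$, the mass from the sites below $k$ has passed $k$, and it forms a peak of height about $(k/b)^\alpha$ at site $k+b$. If $\alpha p<1$, this peak has an $\ell^p$-norm of order $k^{1/p}$, so the orbit stays bounded. However, the tip of the peak visits every site.

To make this precise, write
\[
 1-(1-z)^\alpha=\sum_{j\ge1}\nu_jz^j,\qquad (1-z)^{-\alpha}=\sum_{j\ge0}u_jz^j .
\]
Then $u_0=1$ and, for $j\ge1$,
\[
 \nu_j=\frac{\alpha r_j}j,\quad u_j=\frac{\alpha v_j}j,\quad\text{where}\quad
 r_j:=\prod_{m=1}^{j-1}\Big(1-\frac\alpha m\Big),\quad v_j:=\prod_{m=1}^{j-1}\Big(1+\frac\alpha m\Big).
\]
Thus $\nu_j>0$ and $\sum_j\nu_j=1$. Since $v_{j+1}-v_j=u_j$, we have $v_k=u_0+\dots+u_{k-1}$. The inequalities $1+x\le e^x$ and $(1+1/m)^\alpha\le1+\alpha/m$ give
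\begin{equation}\label{eq:coefficients}
 r_j\le j^{-\alpha}\qquad\text{and}\qquad j^\alpha\le v_j\le3j^\alpha .
\end{equation}
The next lemma computes where a particle lands when it first passes a given site.

\begin{lemma}\label{lem:overshoot}
For $a,b\in\bbN$, one has
\[
 h(b,a):=\sum_{s=0}^{a-1}\nu_{b+s}u_{a-1-s}=\frac{\alpha v_ar_b}{a+b-1}.
\]
If $\gamma:=1/p-\alpha>0$, then the matrix $(h(b,a))_{b,a\in\bbN}$ defines an operator on $\ell^p$ of norm at most $6\pi\alpha/\sin(\pi\gamma)$.
\end{lemma}

\begin{proof}
The identity holds for $a=1$. If it holds for $a$ and all $b$, then
\[
 h(b,a+1)=\nu_bu_a+h(b+1,a)
 =\alpha v_ar_b\Big(\frac\alpha{ab}+\frac{b-\alpha}{b(a+b)}\Big)
 =\frac{\alpha v_ar_b}{a+b}\Big(1+\frac\alpha a\Big),
\]
which is the identity for $a+1$.

By~\eqref{eq:coefficients}, we have $h(b,a)\le6\alpha\,\kappa(b,a)$ with $\kappa(b,a):=(a/b)^\alpha/(a+b)$. For $0<\theta<1$ and $y>0$,
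\[
 \sum_{j\ge1}\frac{j^{-\theta}}{j+y}\le\int_0^\infty\frac{x^{-\theta}}{x+y}\dx x=\frac{\pi y^{-\theta}}{\sin(\pi\theta)} .
\]
Taking $\theta=\gamma$ and $\theta=1-\gamma=\alpha+1/p'$, we obtain
\[
 \sum_a\kappa(b,a)a^{-1/p}\le\frac{\pi b^{-1/p}}{\sin(\pi\gamma)},\qquad
 \sum_b\kappa(b,a)b^{-1/p'}\le\frac{\pi a^{-1/p'}}{\sin(\pi\gamma)} .
\]
Schur's test gives the norm estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrices}]
Let $P:=\sum_j\nu_jS^j$. Then $P$ is a positive contraction for every $\ell^p$-norm, and $M+D=PD\ge0$. For $\lambda\in\Sigma$, put $w_i:=d_i/(\lambda+d_i)$ and $N:=P\operatorname{diag}(w_1,\dots,w_n)$. The matrix $N$ is strictly lower triangular and $\lambda-M=(I-N)(\lambda+D)$. Hence
\begin{equation}\label{eq:resolvent}
 \lambda\Res(\lambda,M)=\lambda(\lambda+D)^{-1}(I-N)^{-1}.
\end{equation}
For $i\le l$, the Neumann series gives
\begin{equation}\label{eq:chains}
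 \big((I-N)^{-1}\big)_{li}=\sum_{i=m_0<\dots<m_q=l}\ \prod_{s=0}^{q-1}\nu_{m_{s+1}-m_s}\,w_{m_s},
\end{equation}
where the sum runs over chains of all lengths $q\ge0$. If all $w_m$ are replaced by $1$, the sum equals $u_{l-i}$, because $(I-P)^{-1}=(I-S)^{-\alpha}$.

(a) Choose $k\in\bbZ$ with $4d_{k+1}\le\modulus\lambda<4d_k$. Call an index $i\in\{1,\dots,n\}$ \emph{fast} if $i\le k$ and \emph{slow} otherwise; one of the two classes may be empty. By~\eqref{eq:sector}, we have $\norm{\lambda(\lambda+D)^{-1}}\le2$ and
\begin{equation}\label{eq:weights}
 \modulus{1-w_i}=\modulus{\frac{\lambda}{\lambda+d_i}}\le8\cdot2^{i-k}\quad(i\text{ fast}),\qquad
 \modulus{w_i}\le2^{k-i}\quad(i\text{ slow}).
\end{equation}
In particular, the product of the $\modulus{w_i}$ over any set of fast indices is at most $e^{16}$. With respect to the splitting into fast and slow indices, write
\[
 N=\begin{bmatrix}N_{\mathrm f}&0\\N_{\mathrm{sf}}&N_{\mathrm s}\end{bmatrix},\qquad
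 (I-N)^{-1}-I=\begin{bmatrix}G_{\mathrm f}-I&0\\G_{\mathrm s}N_{\mathrm{sf}}G_{\mathrm f}&G_{\mathrm s}-I\end{bmatrix},
\]
where $G_{\mathrm f}:=(I-N_{\mathrm f})^{-1}$ and $G_{\mathrm s}:=(I-N_{\mathrm s})^{-1}$. By~\eqref{eq:resolvent}, we have to bound the last block matrix after multiplication by $\lambda(\lambda+D)^{-1}$ from the left. Below, $C$ denotes constants that depend only on $p$ and $\alpha_0$.

\emph{Step 1: The fast block.} By~\eqref{eq:chains}, the $(l,i)$-entry of $G_{\mathrm f}-I$ has modulus at most $e^{16}u_{l-i}\le3e^{16}\alpha(l-i)^{\alpha_0-1}$ for $i<l$, and it vanishes otherwise. As $(1-\alpha_0)p'>1$, each row has $\ell^{p'}$-norm at most $C\alpha$. By~\eqref{eq:weights}, row $l$ is multiplied by a number of modulus at most $8\cdot2^{l-k}$. Summing over $l\le k$ bounds the operator norm of the product by $C\alpha$.

\emph{Step 2: The slow block.} By~\eqref{eq:weights}, $\norm{N_{\mathrm s}}\le1/2$, so $\norm{G_{\mathrm s}}\le2$. Since $\nu_j\le\alpha/j$, column $i$ of $N_{\mathrm s}$ has $\ell^p$-norm at most $C\alpha2^{k-i}$. Summing over $i>k$ gives $\norm{N_{\mathrm s}}\le C\alpha$. Therefore $\norm{G_{\mathrm s}-I}=\norm{G_{\mathrm s}N_{\mathrm s}}\le C\alpha$.

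\emph{Step 3: The mixed block.} For $i\le k<l$, formula~\eqref{eq:chains} yields
\[
 \modulus{(N_{\mathrm{sf}}G_{\mathrm f})_{li}}\le e^{16}\sum_{m=i}^k\nu_{l-m}u_{m-i}=e^{16}\,h(l-k,k+1-i).
\]
Hence $\norm{G_{\mathrm s}N_{\mathrm{sf}}G_{\mathrm f}}\le C\alpha$ by Lemma~\ref{lem:overshoot}. This proves~(a).

(b) Let $\lambda=d_k$. Then $0<w_m<1$ for all $m$, and
\[
 \prod_{m<k}w_m\ge\prod_{j\ge1}(1+2^{-j})^{-1}\ge e^{-1}.
\]
By~\eqref{eq:resolvent} and~\eqref{eq:chains}, the $k$-th entry of $\lambda\Res(\lambda,M)\one$ is at least $\frac1{2e}\sum_{i=1}^ku_{k-i}\ge v_k/6$. For $\lambda=d_k/15$, we use $\lambda/(\lambda+d_k)=1/16$ and $0<w_m<1$ to obtain the upper bound $v_k/16$.
\end{proof}

The maximal ergodic inequality thus fails already at the level of matrices.

\begin{corollary}\label{cor:maximal}
Let $0<\alpha<1/p$. The positive semigroups $(e^{tM_{\alpha,n}})_{t\ge0}$ are bounded on $\ell^p$ uniformly in $n$, by a constant that tends to $1$ as $\alpha\downarrow0$. On the other hand,
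\[
 \Big\lVert\sup_{t>0}C_t\one\Big\rVert_p\ge\Big\lVert\max_{1\le k\le n}d_k\Res(d_k,M_{\alpha,n})\one\Big\rVert_p\ge\frac{n^\alpha}{12}\norm\one_p .
\]
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:matrices}(a) and Lemma~\ref{lem:analytic}. For $\lambda>0$, the operator $\lambda\Res(\lambda,M)=\lambda^2\int_0^\infty te^{-\lambda t}C_t\dx t$ is an average of Ces\`aro means, which gives the first inequality. The second follows from Theorem~\ref{thm:matrices}(b), since $\sum_{k\le n}k^{\alpha p}\ge n^{1+\alpha p}/2$.
\end{proof}

\section{Pointwise asymptotic behaviour}\label{sec:pointwise}

\subsection*{Divergence almost everywhere}

On a sequence space, norm convergence implies pointwise convergence. So Corollary~\ref{cor:maximal} does not yet settle the question of almost everywhere convergence. This is done by our first main result.

\begin{theorem}\label{thm:divergence}
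Let $1<p<\infty$ and $0\le\beta<1/p$. There is a bounded operator $A$ on $L^p(0,1)$ with the following properties.
\begin{enumerate}[\upshape (a)]
\item The semigroup $(e^{tA})_{t\ge0}$ is positive, irreducible, and bounded analytic, and it converges strongly to $0$. In particular, $T:=e^A$ is positive and power-bounded.
\item For almost every $x\in(0,1)$,
\[
 \limsup_{t\to\infty}\frac{(C_t\one)(x)}{(\log t)^\beta}=\infty
 \qquad\text{and}\qquad
 \limsup_{n\to\infty}\frac1{n(\log n)^\beta}\sum_{j=1}^n(T^j\one)(x)=\infty .
\]
\end{enumerate}
For $\beta=0$, either one of the following can be achieved in addition.
\begin{enumerate}[\upshape (a)]\setcounter{enumi}{2}
\item For a given $\varepsilon>0$, one has $\norm{e^{tA}}\le1+\varepsilon$ for all $t\ge0$.
\item The same operator $A$ satisfies~{\upshape(a)} for all $p\in(1,\infty)$.
\end{enumerate}
\end{theorem}

In the proof, we place matrices from Section~\ref{sec:matrices} on disjoint intervals. Each of them sends a weak copy of its state to all earlier intervals. The strength of this coupling is fixed before the size of the matrix, so the travelling peak can be made to outweigh it.

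\begin{proof}[Proof of Theorem~\ref{thm:divergence}]
Let $0<\delta\le1/2$, and let $(\alpha_n)$ be a sequence in $(0,1)$ such that
\begin{equation}\label{eq:parameters}
 \limsup_{n\to\infty}\alpha_n<1/p\qquad\text{and}\qquad\beta\le\alpha_n(1-1/n)\quad\text{for all large }n.
\end{equation}
For instance, $(\alpha_n)$ may be constant with a value in $(\beta,1/p)$. The operator we construct depends only on $\delta$ and $(\alpha_n)$.

\emph{Step 1: The uncoupled operator.} Put $\Omega_n:=(2^{-n},2^{1-n}]$ and $\Omega_{<n}:=(2^{1-n},1]$. Given integers $J_n\ge1$, to be chosen in Step~2, divide $\Omega_n$ into intervals $\Omega_{n,1},\dots,\Omega_{n,J_n}$ of equal length. Let $E_nf\in\bbC^{J_n}$ be the vector of mean values of $f$ over these intervals, and let $\iota_ny:=\sum_iy_i\one_{\Omega_{n,i}}$. For every matrix $X$, the norm of $\iota_nXE_n$ on $L^p$ equals the norm of $X$ on $\ell^p$.

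Write $M_n:=M_{\alpha_n,J_n}$, and let $D_n$ be the corresponding diagonal matrix. Let $D$ be multiplication by the function that equals $d_i$ on each $\Omega_{n,i}$, and set
\[
 A_0:=-D+\sum_{n\ge1}\iota_n(M_n+D_n)E_n .
\]
This operator is bounded, leaves each $L^p(\Omega_n)$ invariant, and satisfies $A_0+D\ge0$. On $L^p(\Omega_n)$, it acts as $M_n$ on the range of $\iota_n$ and as $-D$ on the kernel of $E_n$. Therefore
\begin{equation}\label{eq:inflation}
 \Res(\lambda,A_0)=(\lambda+D)^{-1}+\sum_{n\ge1}\iota_n\big(\Res(\lambda,M_n)-(\lambda+D_n)^{-1}\big)E_n\qquad(\lambda\in\Sigma)
\end{equation}
and $\Delta_p(A_0,D)=\sup_n\Delta_p(M_n,D_n)$. This supremum is finite: Theorem~\ref{thm:matrices}(a) bounds all but finitely many terms, and each single term is finite because $M_n$ has only negative eigenvalues.

\emph{Step 2: The coupling.} Put $J_1:=1$. Let $n\ge2$, and suppose that $J_1,\dots,J_{n-1}$ have been chosen. They determine the restriction of $A_0$ to $L^p(\Omega_{<n})$. On this subspace, \eqref{eq:inflation} involves only finitely many matrices and finitely many values of $D$. So the resolvent of the restriction is bounded on $\Sigma$ by a number $\rho_n\ge1$ that does not depend on $p$. Put $c_n:=\delta\,2^{-2n-1}/\rho_n$, and then choose $J_n$ so large that
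\begin{equation}\label{eq:size}
 c_nJ_n^{\alpha_n/n}\ge n .
\end{equation}
In particular, $J_n\ge n$. Define a positive operator $B_n$ by
\[
 (B_nf)(x):=c_n\one_{\Omega_{<n}}(x)\Big((E_nf)_{\lceil J_nx\rceil}+\int_0^1f(y)\dx y\Big).
\]
Each $\Omega_{n,i}$ has length $2^{-n}/J_n$, so H\"older's inequality gives
\[
 \int_0^1\modulus{(E_nf)_{\lceil J_nx\rceil}}^p\dx x=\frac1{J_n}\sum_i\modulus{(E_nf)_i}^p\le2^n\norm f_p^p .
\]
Hence $\norm{B_n}\le2^{n+1}c_n=\delta2^{-n}/\rho_n$, whatever the value of $J_n$. Let
\[
 B:=\sum_{n\ge2}B_n\qquad\text{and}\qquad A:=A_0+B .
\]

\emph{Step 3: Proof of~{\upshape(a)}.} As $B_n$ maps into $L^p(\Omega_{<n})$, we have $\norm{\Res(\lambda,A_0)B}\le\delta$ for all $\lambda\in\Sigma$. Thus $\Sigma$ lies in the resolvent set of $A$, and
\begin{equation}\label{eq:neumann}
 \Res(\lambda,A)=\sum_{j\ge0}\big(\Res(\lambda,A_0)B\big)^j\,\Res(\lambda,A_0).
\end{equation}
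It follows that
\begin{equation}\label{eq:final-bound}
 \Delta_p(A,D)\le\Delta_p(A_0,D)+2\delta\big(2+\Delta_p(A_0,D)\big).
\end{equation}
By Lemma~\ref{lem:analytic}, the semigroup is bounded analytic. From $A+I\ge B\ge0$ we get $e^{tA}\ge te^{-t}B\ge0$. Moreover, $Bf>0$ almost everywhere whenever $0\ne f\ge0$, so the semigroup is irreducible.

By~\eqref{eq:neumann}, $\lambda\Res(\lambda,A)f\to0$ as $\lambda\downarrow0$ for every $f\in L^p(\Omega_{<n})$. Each such $f$ is therefore the limit of $-A\Res(\lambda,A)f$, and so $A$ has dense range. Bounded analyticity gives $\norm{Ae^{tA}}=O(1/t)$. Hence $e^{tA}\to0$ strongly.

\emph{Step 4: The Abel means diverge.} For $k\in\bbN$, put $g_k:=d_k\Res(d_k,A)\one$. All terms in~\eqref{eq:neumann} are positive for $\lambda>0$, so $g_k\ge0$ and $E_ng_k\ge d_k\Res(d_k,M_n)\one$. Since $d_k+D\le I$, we also have
\[
 g_k\ge(d_k+D)g_k=d_k\one+(A_0+D)g_k+Bg_k\ge B_ng_k .
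\]
Fix $x\in(0,1)$ outside the null set on which one of these countably many inequalities fails. For large $n$, we have $x\in\Omega_{<n}$; put $k:=\lceil J_nx\rceil\ge J_nx$. Theorem~\ref{thm:matrices}(b), \eqref{eq:parameters}, and~\eqref{eq:size} now give
\[
 g_k(x)\ge\frac{c_n}6k^{\alpha_n}\ge\frac{c_n}6(J_nx)^{\alpha_n/n}k^\beta\ge\frac{nx}6\,k^\beta .
\]
As $k\to\infty$ with $n$, we conclude that
\begin{equation}\label{eq:abel}
 \limsup_{k\to\infty}k^{-\beta}g_k(x)=\infty\qquad\text{for almost every }x .
\end{equation}

\emph{Step 5: Proof of~{\upshape(b)}.} For almost every $x$, the function $F(t):=t(C_t\one)(x)$ is increasing. By the Laplace representation of the resolvent and Tonelli's theorem, it satisfies $g_k(x)=d_k^2\int_0^\infty e^{-d_kt}F(t)\dx t$ for all $k$. Suppose that the first upper limit in~(b) is finite at such a point $x$. Then $F(t)\le c(1+t)(\log(e+t))^\beta$ for some $c>0$ and all $t\ge0$. Hence
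\[
 g_k(x)\le c\int_0^\infty e^{-s}(1+s)\big(\log(e+2^ks)\big)^\beta\dx s=O(k^\beta).
\]
By~\eqref{eq:abel}, this happens only on a null set.

Since $A+I\ge0$, the operators $e^{t(A+I)}$ increase with $t$. Thus $e^{tA}\le e\,T^j$ for $j-1\le t\le j$, and so $F(t)\le e\sum_{j=1}^n(T^j\one)(x)$ for $n-1<t\le n$. This gives the second assertion in~(b).

\emph{Step 6: Proof of~{\upshape(c)} and~{\upshape(d)}.} For~(c), take $\alpha_n=\alpha\le1/(2p)$ for all $n$. Then $\Delta_p(A_0,D)\le C\alpha$ by Theorem~\ref{thm:matrices}(a). By~\eqref{eq:final-bound} and Lemma~\ref{lem:analytic}, it suffices to choose $\alpha$ and $\delta$ small. For~(d), take $\alpha_n=1/(n+1)$. Then~\eqref{eq:parameters} holds with $\beta=0$ for every $p$.
\end{proof}

\begin{remarks}
(a) The semigroup in Theorem~\ref{thm:divergence} satisfies the hypotheses of the convergence theorem for analytic, persistently irreducible semigroups in \cite[Section~6]{Arora}. That theorem allows two possible limits: $0$, or a rank-one projection $u\otimes\varphi$ with strictly positive fixed vectors $u$ and $\varphi$ of the semigroup and its dual. For positive semigroups, only the first case permits divergence of the averages. Indeed, in the second case the operators $f\mapsto u^{-1}e^{tA}(uf)$ are contractive on $L^1$ and $L^\infty$ for the measure with density $u\varphi$, so the Dunford--Schwartz ergodic theorem applies.

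(b) For positive, contractive, bounded analytic semigroups, even the orbits converge almost everywhere \cite{LeMerdyXu}. In Theorem~\ref{thm:divergence}, the orbit of $\one$ tends to $0$ in norm but is unbounded at almost every point.
\end{remarks}

\subsection*{Optimality of the exponent}

Positivity does limit the speed of divergence, and eventual positivity is enough for this. The following elementary estimate shows that $1/p$ cannot be replaced by a larger number in Theorem~\ref{thm:divergence}.

\begin{proposition}\label{prop:upper}
Let $(e^{tA})_{t\ge0}$ be an individually eventually positive $C_0$-semigroup on $L^p(\mu)$ with $\sup_{t\ge1}\norm{C_t}<\infty$, and let $\beta>1/p$. Then $(\log t)^{-\beta}C_tf\to0$ almost everywhere as $t\to\infty$, for every $f\in L^p(\mu)$.
\end{proposition}

\begin{proof}
We may assume that $f\ge0$. Choose $t_0$ such that $e^{sA}f\ge0$ for $s\ge t_0$, and put $F(t):=\int_{t_0}^te^{sA}f\dx s$. Then $\norm{F(2^j)}_p=O(2^j)$. Hence $\sum_j\modulus{j^{-\beta}2^{-j}F(2^j)}^p$ is integrable, and its terms tend to $0$ almost everywhere. If $t_0\le2^{j-1}<t\le2^j$, then
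\[
 \modulus{C_tf}\le\frac1t\modulus{\int_0^{t_0}e^{sA}f\dx s}+2\cdot2^{-j}F(2^j),
\]
and the claim follows.
\end{proof}

With sums in place of integrals, the same proof applies to positive power-bounded operators.

\section{Maximal regularity}\label{sec:regularity}

A generator $A$ on a Banach space $X$ has \emph{maximal regularity} if, for every $f\in L^2(0,1;X)$, the mild solution of $u'=Au+f$, $u(0)=0$, belongs to $W^{1,2}(0,1;X)$. The property does not change if the time exponent $2$ is replaced by another number in $(1,\infty)$. For exponentially stable semigroups, it is equivalent to the corresponding property on $(0,\infty)$ \cite{Dore}.

Consider analytic semigroups on the spaces $L^p(\mu)$, $1<p<\infty$, that are \emph{consistent}, i.e., that agree on the intersections of these spaces. The exponents $p$ for which they have maximal regularity form an interval, by interpolation. This interval contains $2$, because analytic semigroups on Hilbert spaces have maximal regularity. Our second main result says that positivity imposes no further restriction.

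\begin{theorem}\label{thm:regularity}
Let $\calI\subseteq(1,\infty)$ be an interval with $2\in\calI$; the case $\calI=\{2\}$ is allowed. There are a measure $\mu$ on a countable set and consistent $C_0$-semigroups $(e^{tA_p})_{t\ge0}$ on $L^p(\mu)$, $1<p<\infty$, with the following properties.
\begin{enumerate}[\upshape (a)]
\item Each semigroup is positive, bounded analytic, and exponentially stable, and $A_p$ has compact resolvent.
\item The operator $A_p$ has maximal regularity if and only if $p\in\calI$.
\end{enumerate}
Given $\varepsilon>0$ and a compact subset of $(1,\infty)$, one can also achieve that $\norm{e^{tA_p}}\le1+\varepsilon$ for all $t\ge0$ and all $p$ in this subset.
\end{theorem}

The \emph{$\ell^2$-bound} of a family of operators on $L^p(\mu)$, $1\le p<\infty$, is the least $c\in[0,\infty]$ such that
\[
 \Big\lVert\Big(\sum_j\modulus{T_jf_j}^2\Big)^{1/2}\Big\rVert_p\le c\,\Big\lVert\Big(\sum_j\modulus{f_j}^2\Big)^{1/2}\Big\rVert_p
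\]
for all finite sequences $(T_j)$ in the family and $(f_j)$ in $L^p(\mu)$. It is finite if and only if the family is $R$-bounded. We use the following theorem of Weis \cite[Theorem~4.2]{Weis01}; see also \cite[Sections~1 and~2]{KunstmannWeis}.

\smallskip
\emph{The generator $A$ of an exponentially stable, bounded analytic semigroup on $L^p(\mu)$, $1<p<\infty$, has maximal regularity if and only if $\{\lambda\Res(\lambda,A):\re\lambda\ge0\}$ has a finite $\ell^2$-bound.}
\smallskip

The building blocks for Theorem~\ref{thm:regularity} live on a dyadic tree. Fix $L\in\bbN$. Let $\calQ$ be the set of all intervals $Q=\{(s-1)2^j+1,\dots,s2^j\}$ with $1\le j\le L$ and $1\le s\le2^{L-j}$. Consider the disjoint union of $\calQ$ and the set of \emph{leaves} $\{1,\dots,2^L\}$. Give each point $Q\in\calQ$ the mass $\modulus Q$, and give each leaf the mass $1$. Put $d_Q:=d_{\min Q}$, and let $D_L$ be multiplication by $d_Q$ at $Q$ and by $d_l$ at the leaf $l$. Define the positive operator $V_L$ by
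\[
 (V_Lx)_Q:=0,\qquad(V_Lx)_l:=\sum_{Q\ni l}x_Q .
\]
For $\eta\ge0$, the matrix
\[
 G_{L,\eta}:=-D_L+\eta V_LD_L
\]
generates a positive semigroup. It is block triangular, so
\begin{equation}\label{eq:corner}
 \lambda\Res(\lambda,G_{L,\eta})=\lambda(\lambda+D_L)^{-1}+\eta K_L(\lambda),
\end{equation}
where $K_L(\lambda)x$ vanishes on $\calQ$ and is given on the leaves by
\[
 (K_L(\lambda)x)_l=\sum_{Q\ni l}\frac{\lambda}{\lambda+d_l}\cdot\frac{d_Q}{\lambda+d_Q}\,x_Q .
\]
Let $\varrho_L(p)$ be the maximum of $1$ and the $\ell^2$-bound of $\{K_L(\lambda):\re\lambda\ge0\}$ on $L^p$.

\begin{lemma}\label{lem:tree}
The numbers $\varrho_L(p)$ are finite, and the following assertions hold.
\begin{enumerate}[\upshape (a)]
\item $\Delta_p(G_{L,\eta},D_L)\le48p\eta$ for all $L$.
\item If $1<p<q<\infty$, there is $\theta\in(0,1)$ such that $\varrho_L(p)\le4\varrho_L(q)^\theta$ for all $L$.
\item $\varrho_L(p)\ge\frac14L^{1/2-1/p}$. In particular, $\varrho_L(p)\to\infty$ as $L\to\infty$ if $p>2$.
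\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:sector}, $\modulus{K_L(\lambda)x}\le4V_L\modulus x$ for all $\lambda\in\Sigma$, and $K_L(0)=0$. So Minkowski's inequality shows that the $\ell^2$-bound on $L^p$ is at most $4\norm{V_L}_{L^p\to L^p}<\infty$.

(a) For a leaf $m$, let $H_mx:=\sum_{Q\ni m}x_Q\one_Q$, regarded as a function on the leaves. The intervals containing $m$ form a chain $Q_1\subset\dots\subset Q_L$ with $\modulus{Q_j}=2^j$. With $Q_0:=\varnothing$, the function $H_mx$ equals $\sum_{i\ge j}x_{Q_i}$ on $Q_j\setminus Q_{j-1}$. Young's inequality therefore gives
\[
 \norm{H_mx}_p\le\Big(\sum_j\Big(\sum_{i\ge j}2^{(j-i)/p}\,2^{i/p}\modulus{x_{Q_i}}\Big)^p\Big)^{1/p}
 \le\frac{\norm x_p}{1-2^{-1/p}}\le2p\norm x_p .
\]
Now let $\lambda\in\Sigma$, and choose $k\in\bbZ$ with $d_k\le\modulus\lambda<2d_k$. Let $l\in Q$ and $a:=\min Q$. By~\eqref{eq:sector},
\[
 \modulus{\frac{\lambda}{\lambda+d_l}\cdot\frac{d_Q}{\lambda+d_Q}}\le8\min\{1,2^{l-k}\}\min\{1,2^{k-a}\}=8\cdot2^{-\modulus{m-k}},
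\]
where $m$ is the point of $\{a,\dots,l\}$ closest to $k$. This point belongs to $Q$. Hence
\[
 \modulus{K_L(\lambda)x}\le8\sum_{m=1}^{2^L}2^{-\modulus{m-k}}H_m\modulus x,
\]
and so $\norm{K_L(\lambda)}\le48p$.

(b) The operator $V_L$ is a contraction on $L^1$, so $\varrho_L(1)\le4$. Apply the Riesz--Thorin theorem for $\ell^2$-valued functions, with $1/p=1-\theta+\theta/q$, to the operators $(f_j)\mapsto(K_L(\lambda_j)f_j)$.

(c) Let $f_Q$ be the indicator function of the single point $Q\in\calQ$. Then
\[
 \Big\lVert\Big(\sum_Q\modulus{f_Q}^2\Big)^{1/2}\Big\rVert_p=\Big(\sum_Q\modulus Q\Big)^{1/p}=(L2^L)^{1/p}.
\]
For $l\in Q$ we have $d_l\le d_Q$, and hence $(K_L(d_Q)f_Q)_l\ge1/4$. Every leaf lies in exactly $L$ intervals. Thus $\big(\sum_Q\modulus{K_L(d_Q)f_Q}^2\big)^{1/2}\ge\sqrt L/4$ at each of the $2^L$ leaves, which gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
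\emph{Step 1: Direct sums.} Fix $\delta>0$, and let $(\eta_L)$ be a sequence in $[0,\delta]$. The matrices $G_{L,\eta_L}$ are invertible. Choose $s_L>0$ so large that the inverse of $s_LG_{L,\eta_L}$ has norm at most $1/L$ on $L^1$ and $L^\infty$, and hence on every $L^p$. On the $L^p$-space of the disjoint union of the trees, consider
\[
 G:=\bigoplus_{L\ge1}s_LG_{L,\eta_L}
\]
with its maximal domain. By Lemmas~\ref{lem:tree}(a) and~\ref{lem:analytic}, $G$ generates consistent, positive, bounded analytic semigroups of norm at most $1+48C_0p\delta$. The operator $G$ has a compact inverse. In particular, $0$ is not in its spectrum, so the semigroups are exponentially stable.

The multiplication operators in~\eqref{eq:corner} have $\ell^2$-bound at most $2$. The $\ell^2$-bound on a direct sum is the supremum of the $\ell^2$-bounds on the summands, and the right half-plane is invariant under scaling. So the theorem of Weis shows that
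\begin{equation}\label{eq:criterion}
 G\text{ has maximal regularity on }L^p\quad\Longleftrightarrow\quad\sup_L\eta_L\varrho_L(p)<\infty .
\end{equation}

\emph{Step 2: The upper endpoint.} Let $b:=\sup\calI$. We choose $(\eta_L)$ such that the conditions in~\eqref{eq:criterion} hold exactly for $p\in(1,2]\cup\calI$. If $b=\infty$, take $\eta_L:=0$.

If $b\in\calI$, take $\eta_L:=\delta/\varrho_L(b)$. For $p\le b$, Lemma~\ref{lem:tree}(b) gives $\eta_L\varrho_L(p)\le4\delta$. For $p>b$, it gives $\eta_L\varrho_L(p)\ge\frac\delta4\varrho_L(p)^{1-\theta}$, which tends to $\infty$ by Lemma~\ref{lem:tree}(c).

If $b<\infty$ and $b\notin\calI$, then $b>2$, and we take $\eta_L:=\delta(1+\log\varrho_L(b))/\varrho_L(b)$. For $p<b$, the sequence $\eta_L\varrho_L(p)$ is bounded because $\varrho_L(p)\le4\varrho_L(b)^\theta$. For $p\ge b$, we have $\varrho_L(p)\ge\varrho_L(b)/4$, so $\eta_L\varrho_L(p)\ge\frac\delta4\log\varrho_L(b)\to\infty$.

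\emph{Step 3: The lower endpoint.} Apply Steps~1 and~2 to the interval $\{p':p\in\calI\}$, and let $\widetilde G$ be the adjoint of the resulting operator. It has all properties in~(a), and its semigroup has norm at most $1+48C_0p'\delta$ on $L^p$. The $\ell^2$-bound of a family on $L^{p'}$ equals that of the adjoint family on $L^p$. Hence $\widetilde G$ has maximal regularity exactly for $p\in\calI\cup[2,\infty)$.

The realisations $A_p$ of $G\oplus\widetilde G$ therefore satisfy~(a) and~(b). The last assertion follows by taking $\delta$ small.
\end{proof}

\begin{remarks}
(a) For fixed $p$, the space $L^p(\mu)$ is isometrically lattice isomorphic to $\ell^p$. One can also replace each atom by an interval of the same mass, as in Step~1 of the proof of Theorem~\ref{thm:divergence}. By the analogue of~\eqref{eq:inflation}, this changes neither $\Delta_p$ nor the $\ell^2$-bounds of the operators $K_L(\lambda)$. So Theorem~\ref{thm:regularity}, apart from compactness of the resolvent, also holds on $L^p(0,\infty)$.

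(b) The matrices from Section~\ref{sec:matrices} give a second counterexample. Let $p<2$ and $1/2<\alpha<1/p$. Testing with $f_1=\dots=f_n=\one$ and using Corollary~\ref{cor:maximal}, we see that $\{d_k\Res(d_k,M_{\alpha,n}):1\le k\le n\}$ has $\ell^2$-bound at least $n^{\alpha-1/2}/12$.
\end{remarks}

\section{Functional calculus}\label{sec:calculus}

Maximal regularity cannot fail for $p=2$, but the $H^\infty$-calculus can.

\begin{theorem}\label{thm:calculus}
Let $1<p<\infty$ and $\varepsilon>0$. There is a positive, bounded analytic $C_0$-semigroup $(e^{tA})_{t\ge0}$ on $\ell^p$ such that $A$ has a compact inverse, $\norm{e^{tA}}\le1+\varepsilon$ for all $t\ge0$, and $-A$ has no bounded $H^\infty$-calculus on any sector $\{z:\modulus{\arg z}<\omega\}$ with $\omega<\pi$.

For $p=2$, this semigroup is not similar to a contraction semigroup on a Hilbert space.
\end{theorem}

\begin{proof}
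Let $A:=\bigoplus_ns_nM_{\alpha,n}$, where $s_n>0$ is so large that $\norm{(s_nM_{\alpha,n})^{-1}}\le1/n$. For small $\alpha>0$, Theorem~\ref{thm:matrices}(a) and Lemma~\ref{lem:analytic} show that $A$ generates a positive, bounded analytic semigroup of norm at most $1+\varepsilon$. The inverse of $A$ is compact. Put
\[
 \psi(z):=\frac1{1+z}-\frac1{1+15z},\qquad
 \varphi_{n,\sigma}(z):=\sum_{k=1}^n\sigma_k\,\psi\Big(\frac z{s_nd_k}\Big)\qquad(\sigma\in\{-1,1\}^n).
\]
For $\modulus{\arg z}<\omega<\pi$, we have $\modulus{\psi(z)}\le c_\omega\min\{\modulus z,\modulus z^{-1}\}$. So the rational functions $\varphi_{n,\sigma}$ vanish at $0$ and $\infty$, and they are bounded on this sector uniformly in $n$ and $\sigma$.

On the $n$-th summand, $\varphi_{n,\sigma}(-A)\one=\sum_k\sigma_ky^{(k)}$, where
\[
 y^{(k)}:=d_k\Res(d_k,M_{\alpha,n})\one-\tfrac{d_k}{15}\Res\big(\tfrac{d_k}{15},M_{\alpha,n}\big)\one .
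\]
By Theorem~\ref{thm:matrices}(b), the $k$-th entry of $y^{(k)}$ is at least $k^\alpha/10$. We average over $\sigma$ and, in the $k$-th coordinate, apply Jensen's inequality to all signs other than $\sigma_k$. This gives
\[
 2^{-n}\sum_\sigma\Big\lVert\sum_k\sigma_ky^{(k)}\Big\rVert_p^p\ge\sum_{k=1}^n\Big(\frac{k^\alpha}{10}\Big)^p\ge\Big(\frac{n^\alpha}{20}\Big)^p\norm\one_p^p .
\]
Thus $\norm{\varphi_{n,\sigma}(-A)}\ge n^\alpha/20$ for some $\sigma$, which excludes a bounded calculus.

If $p=2$ and the semigroup were similar to a contraction semigroup, then von Neumann's inequality would bound $\norm{\varphi_{n,\sigma}(-A)}$ by a fixed multiple of $\sup_{\re z>0}\modulus{\varphi_{n,\sigma}(z)}$. This contradicts the same estimate.
\end{proof}

\end{document}
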